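\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\tilde}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\LM}{\mathrm{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Tatuzawa's theorem at logarithmic width]{Tatuzawa's theorem at logarithmic width for Rankin--Selberg $L$-functions}
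\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n)$ over a number field $F$, and let $\pi'$ run through all such representations of rank at most $n'$. We prove that for each $\epsilon>0$, the functions $L(s,\pi\times\pi')$ have between them at most one real zero satisfying
\[
\beta\geq 1-\frac{\epsilon}{20(n+n')}(C(\pi)C(\pi'))^{-\epsilon}.
\]
The linear dependence on $\epsilon$ gives zero-free regions of logarithmic width without any self-duality hypothesis. We show that every Rankin--Selberg $L$-function has at most one zero in the region
\[
\sigma\geq 1-\frac{1}{20(n+n')\log(C(\pi)C(\pi')(T+1)^{n'[F:\Q]})},\qquad |t|\leq T.
\]
We also prove a version with one exception for all ranks together, and a single inequality, with numerical constants, that controls all zeros of the family near $\re(s)=1$. The main tool is the Rankin--Selberg $L$-function of a non-unitary isobaric sum built from the zeros themselves.
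\end{abstract}

\maketitle

\section{Introduction and the main result}

Let $F$ be a number field. We write $\kF_n$ for the set of cuspidal automorphic representations of $\GL_n(\A_F)$ with unitary central character, and we put $\kF_{\leq n}=\kF_1\cup\dots\cup\kF_n$. For $\pi\in\kF_n$, the contragredient is denoted by $\tilde\pi$, and the analytic conductor, normalized as in \cite{HT2}, by $C(\pi)$. This paper concerns the zeros of $L(s,\pi\times\pi')$ near the line $\re(s)=1$. By a theorem of Shahidi \cite{Shahidi}, there are none on the line.

One expects a zero-free region whose width is the reciprocal of the logarithm of the conductor. Such regions are known, up to one exceptional zero, when a duality is available: one of the factors is self-dual, or the $L$-function is self-dual, or $\pi'$ is a twist of $\tilde\pi$. See \cite[Appendix]{Humphries} and \cite{HT2,HumphriesThorner,W}. For a general pair, Brumley \cite{Brumley} obtained an effective region whose width is a negative power of the conductor.

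Harcos and Thorner \cite{HT1} extended Siegel's theorem \cite{Siegel} to the $\GL_1$-twists of an arbitrary $L(s,\pi\times\pi')$. In \cite[Theorem~1.1]{HT2}, they did the same for Tatuzawa's theorem \cite{Tatuzawa}. They found an effective constant $c=c(n,n',[F:\Q],\epsilon)>0$ such that, as $\chi$ runs through $\kF_1$, all but at most one of the twisted $L$-functions satisfy
\begin{equation}
\label{eq:HT}
L(\sigma,\pi\times(\pi'\otimes\chi))\neq 0,\qquad \sigma\geq 1-c\,(C(\pi)C(\pi')C(\chi))^{-\epsilon},
\end{equation}
while the remaining one has at most one zero there. More recently, Thorner \cite{Thorner} used power sums to prove an ineffective Siegel-type theorem in which one factor is fixed and the other runs through all of $\kF_{n'}$.

In these results, $\epsilon$ is fixed. In Tatuzawa's own theorem, the constant is $\epsilon/10$, so that one may let $\epsilon$ shrink with the conductor and pass from a power of the conductor to its logarithm. We prove a theorem of this strength for all Rankin--Selberg $L$-functions.

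Given $\pi\in\kF_n$, let $\cZ(\pi)$ be the multiset of pairs $(\pi',\beta)$ such that $\pi'\in\bigcup_{m\geq1}\kF_m$ and $\beta\in(0,1)$ is a zero of $L(s,\pi\times\pi')$. The multiplicity of a pair is the order of the zero, and \emph{zeros and pairs are always counted with multiplicity}. Non-real zeros are accounted for, because a zero $\beta+i\gamma$ of $L(s,\pi\times\pi')$ corresponds to the pair $(\pi'\otimes|\cdot|^{i\gamma},\beta)$. For $Q\geq 3$, we put
\[
\cZ(\pi;n',Q)=\{(\pi',\beta)\in\cZ(\pi)\colon \pi'\in\kF_{\leq n'},\ C(\pi')\leq Q\}.
\]

\begin{theorem}
\label{thm:main}
Let $\pi\in\kF_n$ and $n'\geq 1$.
\begin{enumerate}[\upshape(a)]
\item For every $\epsilon>0$, at most one pair $(\pi',\beta)\in\cZ(\pi)$ with $\pi'\in\kF_{\leq n'}$ satisfies
\begin{equation}
\label{eq:main}
\beta\geq 1-\frac{\epsilon}{20(n+n')}(C(\pi)C(\pi'))^{-\epsilon}.
\end{equation}
\item For every $Q\geq 3$, at most one pair $(\pi',\beta)\in\cZ(\pi;n',Q)$ satisfies
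\[
\beta\geq 1-\frac{1}{20(n+n')\log(C(\pi)Q)}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) shows that $c=\epsilon/(20n'(n+n'))$ is admissible in \eqref{eq:HT}, over every number field. It also contains the zero-free regions of \cite{HT1,Thorner}, since the one exceptional zero is less than $1$. Part (b) is a theorem of Landau--Page type. A result of this type is a step in Thorner's proof (see \cite[Section~2.2]{Thorner}), where it compares $L(s,\pi\times\pi_1)$ with $L(s,\pi\times\pi_2)$ when $L(s,\pi_1\times\tilde\pi_2)$ and several related $L$-functions are entire. That setting does not include two zeros of the same $L$-function.
\end{remark}

For the family in \eqref{eq:HT}, the power of $C(\pi)C(\pi')$ can now be replaced by a logarithm.

\begin{corollary}
\label{cor:twists}
Let $\pi\in\kF_n$, $\pi'\in\kF_{n'}$, and $0<\epsilon\leq 1$. There is a character $\psi\in\kF_1$ such that for all $\chi\in\kF_1$, the interval
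\[
\sigma\geq 1-\frac{\epsilon\, C(\chi)^{-\epsilon}}{55(n+n')\log(C(\pi)C(\pi'))}
\]
contains no zero of $L(s,\pi\times(\pi'\otimes\chi))$ if $\pi'\otimes\chi\neq\pi'\otimes\psi$, and at most one zero otherwise.
\end{corollary}

For a single $L$-function, we obtain the width of de la Vall\'ee Poussin's region.

\begin{corollary}
\label{cor:t}
Let $\pi\in\kF_n$, $\pi'\in\kF_{n'}$, and $T\geq 0$. Put $A(t)=C(\pi)C(\pi')(|t|+1)^{n'[F:\Q]}$. In the range $|t|\leq T$, the function $L(\sigma+it,\pi\times\pi')$ has at most one zero with
\[
\sigma\geq 1-\frac{1}{20(n+n')\log A(T)},
\]
and at most $2\log\log A(T)$ zeros with $\sigma\geq 1-1/(40(n+n')\log A(t))$.
\end{corollary}

The dependence on the ranks is mild enough for one exception to serve all of them.

\begin{corollary}
\label{cor:ranks}
Let $\pi\in\kF_n$ and $\epsilon>0$. In the whole of $\cZ(\pi)$, at most one pair $(\pi',\beta)$ satisfies
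\[
\beta\geq 1-\frac{\epsilon^{3/2}}{20}(C(\pi)C(\pi'))^{-(n+n')\epsilon},
\]
where $n'$ is the rank of $\pi'$.
\end{corollary}

Theorem~\ref{thm:main} says that the second largest zero of the family is not too close to $1$. The next theorem treats all zeros near $1$ simultaneously.

\begin{theorem}
\label{thm:sum}
If $\pi\in\kF_n$, $n'\geq 1$, and $Q\geq 3$, then
\[
\sum_{\substack{(\pi',\beta)\in\cZ(\pi;n',Q)\\ \beta\geq 1-10^{-4}}}(C(\pi)Q)^{-10^6(n+n')(1-\beta)}<1.
\]
In particular, for every $k\geq 1$, at most $k$ pairs in $\cZ(\pi;n',Q)$ satisfy
\[
1-\beta\leq\min\Big\{10^{-4},\ \frac{\log(k+1)}{10^6(n+n')\log(C(\pi)Q)}\Big\}.
\]
\end{theorem}

\begin{remark}
For Dirichlet $L$-functions, this is a form of Bombieri's log-free density estimate with zero repulsion \cite[\S6]{Bombieri}. Log-free density estimates for Rankin--Selberg $L$-functions were proved with power sums by Soundararajan and Thorner \cite{ST}, by Brumley, Thorner, and Zaman \cite{BTZ}, and by Pascadi and Thorner \cite{PT}. We have not optimized the exponent. The point of Theorem~\ref{thm:sum} is that the right-hand side is exactly $1$ for all ranks and all fields, so that a term close to $1$ suppresses all the others.
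\end{remark}

\begin{remark}
The statement one would most like to have is Theorem~\ref{thm:main}(b) with no exception. We do not prove this, nor do we prove that an exceptional $L$-function must be self-dual. The exception may change with $\epsilon$, $Q$, or $T$. For Dirichlet $L$-functions, the exception was recently eliminated by OpenAI \cite{OpenAI} (see also \cite{Kerr}). We do not know how to adapt that argument to general $\pi$ and $\pi'$, and we do not use it.
\end{remark}

Our proof returns to Dirichlet series with nonnegative coefficients. Suppose that $L(s,\pi\times\tilde\pi_j)$ vanishes at $1-\delta_j$ for $j\in\{1,2\}$. The Rankin--Selberg square of $\pi\boxplus\pi_1\boxplus\pi_2$ has a triple pole at $s=1$, but only two of its factors vanish at each $1-\delta_j$. This is too few for Siegel's argument; the limitations of such products are discussed in \cite[Section~1.3]{Thorner}. We use instead the \emph{non-unitary} isobaric sum
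\[
\pi\boxplus(\pi_1\otimes|\cdot|^{\delta_1})\boxplus(\pi_2\otimes|\cdot|^{\delta_2}),
\]
and we pair it with its complex conjugate, which is no longer its contragredient. The coefficients remain nonnegative. The pole of $L(s,\pi_j\times\tilde\pi_j)$ moves to $1-2\delta_j$, where it meets two zeros. What is left resembles a Dedekind zeta function: it has one simple pole, and it vanishes at $1-2\delta_1$ and $1-2\delta_2$. To this series we apply the method of Goldfeld \cite{Goldfeld} and Pintz \cite{Pintz}, which evaluates truncated sums at real zeros.

The outcome is best expressed through the logarithmic mean of $a,b>0$, namely
\begin{equation}
\label{eq:LM}
\LM(a,b)=\Big(\int_0^1\frac{du}{ua+(1-u)b}\Big)^{-1}.
\end{equation}
It equals $(a-b)/(\log a-\log b)$ if $a\neq b$, and $a$ if $a=b$. It is homogeneous of degree one and increasing in each variable. All of the results above rest on the following inequality.

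\begin{theorem}
\label{thm:two}
Let $\pi\in\kF_n$, and let $(\pi_1,\beta_1)$ and $(\pi_2,\beta_2)$ be two members of the multiset $\cZ(\pi;n',Q)$ with $\beta_1,\beta_2\geq 3/4$. Then
\[
\LM(1-\beta_1,1-\beta_2)>\frac{1}{20(n+n')\log(C(\pi)Q)}.
\]
\end{theorem}

\section{Properties of $L$-functions}

\subsection{Rankin--Selberg $L$-functions}

The facts in this subsection are standard; see \cite[Section~2]{HT2} and the references there. Each $\pi\in\kF_n$ has a unique expression $\pi^*\otimes|\cdot|^{it_\pi}$ in which $t_\pi\in\R$ and the central character of $\pi^*$ is trivial on the diagonal copy of the positive reals. We write $\pi\sim\pi'$ when $\pi^*=\pi'^*$. All Dirichlet series below are indexed by positive integers, ideals of equal norm being grouped together.

Let $\pi\in\kF_n$ and $\pi'\in\kF_{n'}$. In this section, $L(s)=L(s,\pi\times\tilde\pi')$, and $d=nn'[F:\Q]$ is its degree. For $\re(s)>1$, the function $L(s)$ is an absolutely convergent Euler product with $nn'$ local roots at each prime ideal $\kp$, all of modulus at most $\N\kp$. Hence the coefficients $a(m)$ of either $L(s)$ or $1/L(s)$ satisfy
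\begin{equation}
\label{eq:trivial}
\sum_{m\geq 1}|a(m)|m^{-\sigma}\leq\zeta(\sigma-1)^d,\qquad\sigma>2.
\end{equation}
If $\pi\not\sim\pi'$, then $L(s)$ is entire. If $\pi\sim\pi'$, then its only singularity is a simple pole at
\[
p=1-i(t_\pi-t_{\pi'}).
\]
It has no zeros with $\re(s)\geq 1$, it grows at most polynomially in vertical strips, and
\begin{equation}
\label{eq:conj}
L(s,\pi'\times\tilde\pi)=\overline{L(\overline{s},\pi\times\tilde\pi')}.
\end{equation}

Let $q\geq1$ be the norm of the conductor of $L(s)$, multiplied by the $nn'$-th power of the absolute discriminant of $F$. The archimedean factor has the form
\[
L_\infty(s)=\prod_{v\mid\infty}\prod_{j=1}^{nn'}\Gamma_v(s+\mu_j(v)),\qquad \re(\mu_j(v))\geq-1,
\]
where $\Gamma_v(s)$ is $\pi^{-s/2}\Gamma(s/2)$ for real $v$ and $2(2\pi)^{-s}\Gamma(s)$ for complex $v$. Put $P(s)=(s-p)(s-p+1)$ if $\pi\sim\pi'$, and $P(s)=1$ otherwise. Then $\Lambda(s)=P(s)q^{s/2}L_\infty(s)L(s)$ is entire of order one, and $\Lambda(s)=W\overline{\Lambda(1-\overline{s})}$ with $|W|=1$. We define
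\[
C(it,\pi\times\tilde\pi')=q\prod_{v\mid\infty}\prod_{j=1}^{nn'}(|\mu_j(v)+it|+3)^{[F_v:\R]},\qquad C(\pi\times\tilde\pi')=C(0,\pi\times\tilde\pi').
\]
When $\pi'$ is trivial, this defines $C(\pi)$. Note that $C(\tilde\pi)=C(\pi)\geq 3^{n[F:\Q]}$. We have
\begin{equation}
\label{eq:BH}
C(\pi\times\tilde\pi')\leq C(\pi)^{n'}C(\pi')^{n}\qquad\text{and}\qquad 9^d\leq C(\pi)^{n'}C(\pi')^{n}.
\end{equation}
The first inequality is \cite[Lemma~A.1]{W}. It is local in nature, so the normalization of the central characters plays no role.

\subsection{Isobaric sums}

Write $\log L(s,\pi\times\tilde\pi')=\sum_{m\geq 2}b_{\pi,\pi'}(m)m^{-s}$. Hoffstein and Ramakrishnan \cite[Lemma~a]{HR} proved that $\log L(s,\Pi\times\tilde\Pi)$ has nonnegative coefficients whenever $\Pi$ is an isobaric sum of unitary cuspidal representations. We use this in the form emphasized by Lichtman and Pascadi \cite{LP}.

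\begin{lemma}
\label{lem:psd}
If $\pi_1,\dots,\pi_\ell$ are unitary cuspidal representations and $m\geq 2$, then the matrix $(b_{\pi_j,\pi_k}(m))_{j,k}$ is positive semidefinite.
\end{lemma}

\begin{proof}
Let $\Pi$ be the isobaric sum containing $e_j$ copies of $\pi_j\otimes|\cdot|^{iu_j}$ for each $j$. We find that $\sum_{j,k}z_j\overline{z_k}b_{\pi_j,\pi_k}(m)\geq 0$ for $z_j=e_jm^{-iu_j}$. The positive multiples of such vectors are dense in $\CC^\ell$.
\end{proof}

\subsection{Convexity}

We need a bound that is uniform in the degree. This is easiest to obtain well to the left of the critical strip.

\begin{lemma}
\label{lem:convex}
If $-5/2\leq\sigma\leq-3/2$, then $|L(\sigma+it)|\leq 5^{-d}C(\pi\times\tilde\pi')^{1/2-\sigma}e^{dt^2/9}$.
\end{lemma}

\begin{proof}
Put $C=C(\pi\times\tilde\pi')$. Let $k\in\{2,3\}$ and $s=1/2-k+it$, so that $1-\overline{s}=s+2k$. The quotient $\Gamma_v(s+\mu+2k)/\Gamma_v(s+\mu)$ is a product of $k[F_v:\R]$ factors $(\mu+it+h)/(2\pi)$ with $|h|\leq 5/2$. Each of them has modulus at most $(|\mu|+3)e^{|t|/3}/(2\pi)$. The functional equation and \eqref{eq:trivial} therefore give
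\[
|L(s)|\leq C^k\big(\zeta(k-\tfrac12)(2\pi)^{-k}e^{k|t|/3}\big)^d.
\]
Since $k|t|/3-t^2/9\leq k^2/4$, the function $f(s)=L(s)C^{s-1/2}e^{d(s+2)^2/9}$ satisfies
\[
|f(s)|^{1/d}\leq\zeta(k-\tfrac12)(2\pi)^{-k}e^{k^2/4+1/36}
\]
on the line $\re(s)=1/2-k$. The right-hand side is less than $0.19$ for $k=2$ and less than $0.06$ for $k=3$. Between the two lines, $f$ is holomorphic and tends to zero as $|t|\to\infty$. Hence $|f|\leq 5^{-d}$ there by the maximum principle.
\end{proof}

\subsection{The logarithmic derivative}

The next lemma is a variant of \cite[Lemma~3.1]{W}.

\begin{lemma}
\label{lem:logder}
If $s=\sigma+it$ and $1<\sigma\leq 5/4$, then
\[
\sum_{\substack{L(\rho)=0\\ \re(\rho)>0}}\re\frac{1}{s-\rho}\leq\re\frac{L'}{L}(s)+\re\frac{1}{s-p}+\frac12\log C(it,\pi\times\tilde\pi')+\frac15,
\]
where the term involving $p$ is omitted if $\pi\not\sim\pi'$.
\end{lemma}

\begin{proof}
Hadamard's factorization and the functional equation show that $\re(\Lambda'/\Lambda)(s)$ is the sum of $\re(1/(s-\rho))$ over the zeros of $\Lambda$ (see \cite[Theorem~5.6]{IK}). The remaining zeros of $L(s)$ with positive real part are among the points $-\mu_j(v)$. We account for them by adding the positive number $\re(1/(s+\mu))$ for each $\mu=\mu_j(v)$. Binet's formula gives $\re(\Gamma'/\Gamma)(z)\leq\log|z|+1/12$ for $\re(z)\geq 1$, and so
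\begin{align*}
\re\Big(\frac{\Gamma_v'}{\Gamma_v}(s+\mu)+\frac{1}{s+\mu}\Big)
&\leq\frac{[F_v:\R]}{2}\Big(\log\frac{|\mu+it|+13/4}{2\pi}+\frac1{12}\Big)\\
&\leq\frac{[F_v:\R]}{2}\Big(\log(|\mu+it|+3)-\frac85\Big).
\end{align*}
The lemma follows, since $\re(1/(s-p+1))\leq 1$ and $1-4d/5\leq 1/5$.
\end{proof}

One configuration in Theorem~\ref{thm:two} will need the classical argument of de la Vall\'ee Poussin. Apart from the constant, the following bound goes back to Humphries and Thorner \cite{HumphriesThorner}.

\begin{lemma}
\label{lem:nonreal}
Let $\pi\in\kF_n$, $\pi'\sim\pi$, and $\pi'\neq\pi$. If $\delta>0$ and $L(1-\delta,\pi\times\tilde\pi')=0$, then $\delta\geq 1/(38n\log(C(\pi)C(\pi')))$.
\end{lemma}

\begin{proof}
Put $\gamma=t_\pi-t_{\pi'}\neq 0$ and $\ell=n\log(C(\pi)C(\pi'))>2$. We may assume that $\delta\leq 1/16$. The function $L(s,\pi\times\tilde\pi)$ vanishes at the two points $1-\delta\pm i\gamma$.

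Let $C_k=C(ik\gamma,\pi\times\tilde\pi)$. Since $C_0=C(\pi\times\tilde\pi)=C(\pi'\times\tilde\pi')$ and $C_1=C(\pi\times\tilde\pi')$, we have $C_0,C_1\leq e^\ell$ by \eqref{eq:BH}. For $k\in\{2,3\}$, the inequality
\[
|\mu+ik\gamma|+3\leq k|\mu+i\gamma|+(k-1)|\mu|+3\leq(|\mu+i\gamma|+3)(|\mu|+3)
\]
shows that $C_k\leq e^{2\ell}$.

Let $(a_0,a_1,a_2,a_3)=(5,8,4,1)$, so that $\sum_ka_k\cos k\theta=(1+\cos\theta)(1+2\cos\theta)^2\geq 0$. We apply Lemma~\ref{lem:logder} to $L(s,\pi\times\tilde\pi)$ at $s=1+4\delta+ik\gamma$, retain only the two zeros above, and sum with the weights $a_k$. The logarithmic derivatives make a nonpositive contribution by Lemma~\ref{lem:psd}. With $u_k=\re(1/(4\delta+ik\gamma))$ and $v_k=\re(1/(5\delta+ik\gamma))$, we obtain
\[
8v_0+14v_1+9v_2+4v_3+v_4\leq 5u_0+8u_1+4u_2+u_3+\tfrac{23}{2}\ell+\tfrac{18}{5}.
\]
As $0<u_k\leq\frac54v_k$, it follows that $7/(20\delta)=8v_0-5u_0\leq 13.3\ell$. This is the claimed bound.
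\end{proof}

\section{Goldfeld--Pintz type arguments}

\subsection{Smoothed sums}

For $x\geq 1$ and $V>0$, put
\begin{equation}
\label{eq:K}
K(z)=x^ze^{Vz^2/2},\qquad w(m)=\frac{1}{2\pi i}\int_{(1)}m^{-z}K(z)\frac{dz}{z}.
\end{equation}
Then $w(m)$ is the probability that a Gaussian variable of mean $\log x$ and variance $V$ exceeds $\log m$. In particular, $0<w(m)<1$, we have $w(m)\geq 1/2$ exactly when $m\leq x$, and
\begin{equation}
\label{eq:chernoff}
w(m)\leq m^{-h}K(h),\qquad h\geq 0.
\end{equation}

Suppose that $Z(s)=\sum a(m)m^{-s}$ converges absolutely for $\re(s)>1$ and continues to $\CC$ with polynomial growth in vertical strips. Suppose that its only possible singularity is a simple pole with residue $\kappa$ at a point $p$ with $\re(p)=1$. For $1/2\leq\sigma\leq 5/4$ and $\sigma\neq p$, a contour shift gives
\begin{equation}
\label{eq:smooth}
\sum_{m\geq1}\frac{a(m)w(m)}{m^\sigma}=Z(\sigma)+\kappa\frac{K(p-\sigma)}{p-\sigma}+E(\sigma),\qquad
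E(\sigma)=\frac{1}{2\pi i}\int_{(-2)}Z(s)\frac{K(s-\sigma)}{s-\sigma}\,ds.
\end{equation}

\subsection{Series with two real zeros}

\begin{lemma}
\label{lem:pintz}
Let $D(s)=\sum a(m)m^{-s}$ converge for $\re(s)>1$, with $a(1)=1$ and $a(m)\geq 0$. Assume that $(s-1)D(s)$ is entire, with polynomial growth in vertical strips, and that
\begin{equation}
\label{eq:growth}
|D(-2+it)|\leq 5^{-d}e^{5\cL/2+dt^2/9},\qquad t\in\R,
\end{equation}
for some numbers $d$ and $\cL$ with $9\leq d\leq\cL/2$. If $1-\eta_1$ and $1-\eta_2$ are two zeros of $D(s)$ in $[1/2,1)$, then $\LM(\eta_1,\eta_2)\geq 1/(1.1\cL)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:smooth} with $Z=D$, $p=1$, and $K(z)=e^{\cL z+dz^2/8}$. Let $1/2\leq\sigma<1$ and $z=-2-\sigma+it$, so that $-3\leq\re(z)\leq-5/2$. By \eqref{eq:growth},
\[
\frac{1}{2\pi}\int_\R|D(-2+it)K(z)|\,dt\leq\frac{(e^{9/8}/5)^d}{2\pi}\int_\R e^{-dt^2/72}\,dt<\frac1{90}.
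\]
Moreover, $|1/z|\leq 2/5$, and the derivative of $K(z)/z$ is $K(z)(\cL/z+d/4-1/z^2)$, whose modulus is at most $0.6\cL|K(z)|$. Hence
\[
|E(\sigma)|\leq 0.01,\qquad |E'(\sigma)|\leq 0.01\cL.
\]
The left-hand side of \eqref{eq:smooth} is a nonincreasing function of $\sigma$, and it is at least $w(1)\geq 1/2$. Therefore, the real-valued function
\[
S(\sigma)=D(\sigma)+\kappa\frac{K(1-\sigma)}{1-\sigma}
\]
satisfies $S(\sigma)\geq 0.49$ and $S'(\sigma)\leq 0.01\cL$. Evaluating $S$ at a zero of $D$, we see that $\kappa>0$. Now consider
\[
h(\sigma)=\log\frac{(1-\sigma)S(\sigma)}{\kappa K(1-\sigma)}=\log\Big(1+\frac{(1-\sigma)D(\sigma)}{\kappa K(1-\sigma)}\Big).
\]
On $[1/2,1)$, this function has the same zeros as $D$, with the same multiplicities, and
\[
h'(\sigma)=\frac{S'}{S}(\sigma)+\cL+\frac{d(1-\sigma)}{4}-\frac{1}{1-\sigma}\leq 1.1\cL-\frac{1}{1-\sigma}.
\]
Put $\sigma=1-u\eta_1-(1-u)\eta_2$ and integrate over $0\leq u\leq 1$. The integral of $h'(\sigma)$ is zero, also when $\eta_1=\eta_2$, and the lemma follows from \eqref{eq:LM}.
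\end{proof}

\begin{remark}
The logarithmic mean is the natural quantity here. Let $x>1$ and $0<\kappa<1/(e\log x)$. The function $1+\kappa x^{1-s}/(s-1)$ is the Mellin transform of a positive measure, and it has two real zeros $1-\eta_1$ and $1-\eta_2$. They satisfy $\LM(\eta_1,\eta_2)=1/\log x$ exactly.
\end{remark}

\section{Key propositions}

The first proposition supplies the series to which Lemma~\ref{lem:pintz} will be applied.

\begin{proposition}
\label{prop:D}
Let $\pi_0,\pi_1,\pi_2$ be unitary cuspidal representations, and let $(\tilde\pi_1,1-\delta_1)$ and $(\tilde\pi_2,1-\delta_2)$ be two members of $\cZ(\pi_0)$. Assume that we are not in the case
\begin{equation}
\label{eq:bad}
\delta_1=\delta_2,\qquad\pi_1=\pi_0\otimes|\cdot|^{i\gamma},\qquad\pi_2=\pi_0\otimes|\cdot|^{-i\gamma},\qquad\gamma\neq 0.
\end{equation}
Put $\delta_0=0$ and $J=\{j\in\{1,2\}\colon\pi_j\neq\pi_0\}$, and define
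\[
D(s)=\prod_{j,k\in J\cup\{0\}}L(s+\delta_j+\delta_k,\pi_j\times\tilde\pi_k).
\]
Then $D(s)$ has nonnegative Dirichlet coefficients, $(s-1)D(s)$ is entire, and $D(s)$ has two zeros $1-\eta_1$ and $1-\eta_2$ with $\eta_j\in\{\delta_j,2\delta_j\}$.
\end{proposition}

The second proposition is needed only for Theorem~\ref{thm:sum}.

\begin{proposition}
\label{prop:density}
Let $\pi\in\kF_n$, $n'\geq1$, $Q\geq 3$, and $0<r\leq 10^{-4}$. Put
\begin{equation}
\label{eq:Ldef}
\cL=\max\{2(n+n')\log(C(\pi)Q),\,1/r\}.
\end{equation}
At most $e^{7000r\cL}$ pairs $(\pi',\beta)\in\cZ(\pi;n',Q)$ satisfy $\beta\geq 1-r$.
\end{proposition}

\subsection{A non-unitary isobaric sum}

\begin{proof}[Proof of Proposition~\ref{prop:D}]
The $m$-th coefficient of $\log D(s)$ is $\sum_{j,k}m^{-\delta_j}m^{-\delta_k}b_{\pi_j,\pi_k}(m)$, which is nonnegative by Lemma~\ref{lem:psd}. Hence $D(s)$ has nonnegative coefficients.

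Write $t_j=t_{\pi_j}$, and let $L_{jk}(s)$ be the factor of $D(s)$ indexed by $(j,k)$. This factor is entire unless $\pi_j\sim\pi_k$, in which case it has one simple pole, at
\[
p_{jk}=1-\delta_j-\delta_k-i(t_j-t_k).
\]
Let $j\in J$, $k\in J\cup\{0\}$, and $\pi_j\sim\pi_k$. Then $L_{0k}(s)=L(s+\delta_k+i(t_j-t_k),\pi_0\times\tilde\pi_j)$. The hypothesis and \eqref{eq:conj} give
\begin{equation}
\label{eq:list}
L_{0k}(p_{jk})=0\qquad\text{and}\qquad L_{k0}(p_{kj})=0.
\end{equation}

We check that, as $(j,k)$ varies, \eqref{eq:list} does not list any zero of any factor more often than its multiplicity. A repetition can arise in two ways. First, we might have $p_{1k}=p_{2k}$ (equivalently, $p_{k1}=p_{k2}$) with $\pi_1\sim\pi_k\sim\pi_2$. Then $(\pi_1,\delta_1)=(\pi_2,\delta_2)$, and the zero is multiple by hypothesis. Second, in the factor $L_{00}$, we might have $p_{j0}=p_{0l}$ with $j,l\in J$ and $\pi_j\sim\pi_0\sim\pi_l$. Then $\delta_j=\delta_l$ and $t_j-t_0=t_0-t_l$. For $j=l$ this contradicts $j\in J$, and for $j\neq l$ it is the excluded case \eqref{eq:bad}.

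To each pole $p_{jk}$ with exactly one index equal to $0$, the list \eqref{eq:list} assigns one zero at the same point. To each pole $p_{jk}$ with $j,k\in J$, it assigns two, one from $L_{0k}$ and one from $L_{j0}$. Thus every pole other than $p_{00}=1$ is cancelled, and for each $j\in J$ a zero at $p_{jj}=1-2\delta_j$ is left over. Finally, if $j\in\{1,2\}$ is not in $J$, then $1-\delta_j$ is a zero of $L_{00}$. It has not been used, because the zeros of $L_{00}$ in \eqref{eq:list} are not real.
\end{proof}

\subsection{Sieved Rankin--Selberg series}

For Proposition~\ref{prop:density}, we insert weights of Selberg's type into both factors. The use of such weights together with duality and positive semidefiniteness is in the spirit of \cite{BTZ,PT}. Here, weights of two different lengths will also serve to detect the zeros.

Let $\tau$ and $\tau'$ be unitary cuspidal representations. Let $\lambda(m)$ and $\nu(m)$ be the coefficients of $L(s,\tau\times\tilde\tau')$ and of its reciprocal. For bounded functions $\phi$ and $\phi'$ on the positive integers, define
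\begin{equation}
\label{eq:Z}
Z(s)=L(s,\tau\times\tilde\tau')\sum_{h,k,l\geq1}\frac{\nu(h)\nu(k)\lambda(l)\phi(hl)\overline{\phi'(kl)}}{(hkl)^s}=\sum_{m\geq1}\frac{a(m;\tau,\phi;\tau',\phi')}{m^s}.
\end{equation}

\begin{lemma}
\label{lem:psd2}
For each $m$, the coefficient $a(m;\tau,\phi;\tau',\phi')$ is a positive semidefinite kernel on the set of pairs $(\tau,\phi)$.
\end{lemma}

\begin{proof}
Suppose first that $\phi(h)=h^{-u}$ and $\phi'(h)=h^{-v}$ with integers $u,v\geq 0$. With $L(s)=L(s,\tau\times\tilde\tau')$, we then have
\[
Z(s)=\frac{L(s)L(s+u+v)}{L(s+u)L(s+v)}=\exp\Big(\sum_{k\geq2}\frac{b_{\tau,\tau'}(k)(1-k^{-u})(1-k^{-v})}{k^s}\Big).
\]
For such functions, the claim follows from Lemma~\ref{lem:psd} and the Schur product theorem. In general, the coefficient is sesquilinear in $(\phi,\phi')$, and it depends only on their values at the divisors of $m$. The functions $h^{-u}$ span all functions on this finite set, by Vandermonde's determinant.
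\end{proof}

For the rest of the section, we keep the notation of Proposition~\ref{prop:density}, so $r\cL\geq1$. Each of $\tau$ and $\tau'$ is either $\pi$ or a member of $\kF_{\leq n'}$ of conductor at most $Q$. By \eqref{eq:BH}, the function $L(s,\tau\times\tilde\tau')$ has analytic conductor at most $e^\cL$ and degree at most $\cL/2$. Lemma~\ref{lem:logder} gives
\begin{equation}
\label{eq:mertens}
\Big|\frac{L'}{L}(\sigma,\tau\times\tilde\tau')\Big|\leq\frac{1}{\sigma-1}+\cL,\qquad 1<\sigma\leq\frac54,
\end{equation}
when $\tau=\tau'$, and Lemma~\ref{lem:psd} extends this bound to all $\tau$ and $\tau'$. We write $K_x$ and $w_x$ for the functions in \eqref{eq:K} with $V=\cL$. Finally, with $\lambda(m)$ the coefficients of $L(s,\tau\times\tilde\tau)$, we put
\[
G_\tau(y)=\sum_{m\leq y}\frac{\lambda(m)}{m^{1+r}},\qquad\phi_{\tau,y}(h)=\frac{G_\tau(y/h)}{G_\tau(y)}.
\]
The function $\phi_{\tau,y}$ takes values in $[0,1]$, equals $1$ at $h=1$, and vanishes for $h>y$.

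\begin{lemma}
\label{lem:sieve}
Let $y,y'\geq e^{4\cL}$ and $x\geq(yy')^3e^{6\cL}$. Let $Z(s)=\sum a(m)m^{-s}$ be given by \eqref{eq:Z} with $\phi=\phi_{\tau,y}$ and $\phi'=\phi_{\tau',y'}$, so that $a(1)=1$.
\begin{enumerate}[\upshape(i)]
\item If $(\tau,y)=(\tau',y')$, then $\sum_{m\geq2}a(m)m^{-1-r}\leq 4(e^{\cL}/y)^{r/2}\leq 1$.
\item In \eqref{eq:smooth} with $K=K_x$, we have $|E(\sigma)|\leq e^{-3\cL}$ for $3/4\leq\sigma\leq5/4$.
\item If $\tau\sim\tau'$, then the residue $\kappa$ of $Z(s)$ satisfies $|\kappa|K_x(-r)\leq 3r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $L(s)=L(s,\tau\times\tilde\tau)$. Since $\nu$ is the Dirichlet inverse of $\lambda$, the sum $\sum_h\nu(h)h^{-1-r}\phi(hl)$ equals $1/G_\tau(y)$ for $l\leq y$ and vanishes otherwise. Hence $Z(1+r)=L(1+r)/G_\tau(y)$. Rankin's trick and an integration of \eqref{eq:mertens} give
\[
1-\frac{G_\tau(y)}{L(1+r)}\leq y^{-r/2}\frac{L(1+r/2)}{L(1+r)}\leq 2(e^\cL/y)^{r/2}\leq 2e^{-3/2}<\frac12.
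\]
It remains to use $1/(1-\theta)\leq 1+2\theta$ for $0\leq\theta\leq1/2$.

(ii) The triple sum in \eqref{eq:Z} is supported on $hkl\leq yy'$. By \eqref{eq:trivial} with $\sigma=3$, its modulus on $\re(s)=-2$ is at most $(yy')^5\zeta(2)^{3d}$, where $d$ is the degree. Since $\zeta(2)^3<5$, Lemma~\ref{lem:convex} gives
\[
|Z(-2+it)|\leq(yy')^5e^{5\cL/2+\cL t^2/18}.
\]
Also, $|K_x(-2-\sigma+it)|\leq x^{-2}e^{11\cL/2-\cL t^2/2}$. Thus $|E(\sigma)|\leq(yy')^5e^{8\cL}x^{-2}\leq e^{-3\cL}$.

(iii) At $\sigma=1+r$, the series $Z(\sigma)$ converges absolutely. Therefore, \eqref{eq:smooth} and (ii) yield
\begin{equation}
\label{eq:tail}
\Big|\sum_{m\geq1}\frac{a(m)(1-w_x(m))}{m^{1+r}}+\kappa\frac{K_x(p-1-r)}{p-1-r}\Big|\leq e^{-3\cL}.
\end{equation}
This also holds when $\tau\not\sim\tau'$, with $\kappa=0$. If $\tau\sim\tau'$, then replacing $\tau'$ by $\tau$ translates $Z(s)$ vertically and preserves $\kappa$. So we may assume that $p=1$. By Lemma~\ref{lem:psd2}, part (i), and Cauchy--Schwarz, the sum in \eqref{eq:tail} has modulus at most $2$. The claim follows.
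\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Write the pairs to be counted as $(\tilde\tau,\beta)$. We call a collection $(\tilde\tau_j,\beta_j)$ of them \emph{spaced} if $|t_{\tau_j}-t_{\tau_k}|\geq r$ whenever $j\neq k$ and $\tau_j\sim\tau_k$. We first bound the size of a finite spaced collection. Put
\[
y_1=e^{4\cL},\qquad x_1=e^{30\cL},\qquad X=e^{31\cL},\qquad y_2=e^{300\cL},\qquad x_2=e^{1000\cL}.
\]
Discard the pairs with $\tau_j\sim\pi$ and $|t_{\tau_j}-t_\pi|<30rx_2^{2r}$. There are at most $61e^{2000r\cL}$ of these. Let $H$ pairs remain, and assume for the moment that $H\leq e^{3\cL}$.

By Lemma~\ref{lem:psd2}, for each $m$ we can attach a vector $g(m)$ to $(\pi,\phi_{\pi,y_2})$, and a vector $f_j(m)$ to each $(\tau_j,\phi_{\tau_j,y_1})$, all in $\CC^{H+1}$, so that their inner products are the corresponding $m$-th coefficients in \eqref{eq:Z}.

\emph{Step 1: a large sieve inequality.} Define
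\[
\Omega(m)=r\int_{x_1}^{x_1e^{1/r}}(1-w_x(m))\frac{dx}{x},\qquad
B_{jk}=\sum_{m\geq1}\frac{\langle f_j(m),f_k(m)\rangle\Omega(m)}{m^{1+r}}.
\]
Then $0<\Omega(m)<1$, and $\Omega(m)\geq1/2$ for $m>X$. If $\re(z)=-r$, then
\[
\Big|r\int_{x_1}^{x_1e^{1/r}}K_x(z)\frac{dx}{x}\Big|\leq\frac{2rK_{x_1}(-r)}{|z|}.
\]
Averaging \eqref{eq:tail} over $x$ and using Lemma~\ref{lem:sieve}(iii), we find that
\[
|B_{jk}|\leq e^{-3\cL}+\frac{6r^2}{r^2+(t_{\tau_j}-t_{\tau_k})^2},
\]
where the last term is present only if $\tau_j\sim\tau_k$. By the spacing,
\[
\sum_k|B_{jk}|\leq 1+6\sum_{l\in\mathbb{Z}}\frac{1}{1+l^2}<20.
\]
So the Gram matrix $(B_{jk})$ has operator norm at most $20$. By duality, for all vectors $c(m)$,
\begin{equation}
\label{eq:LS}
\sum_{j}\Big|\sum_{m>X}\frac{\langle c(m),f_j(m)\rangle}{m^{1+r}}\Big|^2\leq 20\sum_{m>X}\frac{\|c(m)\|^2}{\Omega(m)m^{1+r}}\leq 40\sum_{m>X}\frac{\|c(m)\|^2}{m^{1+r}},
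\end{equation}
provided that the last sum is finite.

\emph{Step 2: detecting the zeros.} The function $Z(s)=\sum_m\langle g(m),f_j(m)\rangle m^{-s}$ is the product of $L(s,\pi\times\tilde\tau_j)$ and a Dirichlet polynomial, so it vanishes at $\beta_j$. Apply \eqref{eq:smooth} with $\sigma=\beta_j$ and $K=K_{x_2}$. The polar term occurs only if $\tau_j\sim\pi$. In that case, by Lemma~\ref{lem:sieve}(iii), its modulus is at most
\[
\frac{|\kappa|K_{x_2}(r)}{|t_{\tau_j}-t_\pi|}\leq\frac{3rx_2^{2r}}{|t_{\tau_j}-t_\pi|}\leq\frac1{10}.
\]
On the left-hand side of \eqref{eq:smooth}, the term $m=1$ is at least $1/2$. By Cauchy--Schwarz and Lemma~\ref{lem:sieve}(i), the terms with $2\leq m\leq X$ contribute at most
\[
2X^{2r}(e^\cL/y_2)^{r/4}\leq 2e^{-12r\cL}<\frac1{10}.
\]
In view of Lemma~\ref{lem:sieve}(ii), the entire function
\[
A_j(z)=\sum_{m>X}\langle g(m),f_j(m)\rangle m^{z-1}w_{x_2}(m)
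\]
satisfies $|A_j(1-\beta_j)|\geq1/4$. Since $0<1-\beta_j\leq r$, Cauchy's integral formula shows that the mean of $|A_j(z)|^2$ over the circle $|z|=2r$ is at least $1/64$.

\emph{Step 3: counting.} For $|z|=2r$, take $c(m)=m^{z+r}w_{x_2}(m)g(m)$ in \eqref{eq:LS}. By \eqref{eq:chernoff}, we have $\|c(m)\|\leq K_{x_2}(3r)\|g(m)\|$. Averaging over the circle and using Lemma~\ref{lem:sieve}(i), we obtain
\begin{equation}
\label{eq:H}
H\leq 2560K_{x_2}(3r)^2\leq 2560e^{6001r\cL}.
\end{equation}
Since $r\leq10^{-4}$, this is less than $e^\cL$. If we had $H>e^{3\cL}$, then \eqref{eq:H} would fail for a subcollection of size $\lfloor e^{3\cL}\rfloor$. So our assumption on $H$ always holds, and every spaced collection has at most $2621e^{6001r\cL}$ members.

Now take a maximal spaced collection. Every pair to be counted corresponds to a zero $\rho=\beta+i\gamma$ of some $L(s,\pi\times\tilde\tau_j)$ with $1-r\leq\beta<1$ and $|\gamma|\leq r$. Such a zero satisfies $\re(1/(1+r-\rho))\geq 2/(5r)$. By Lemma~\ref{lem:logder} at $s=1+r$ and \eqref{eq:mertens}, there are at most $(5r/2)(2/r+2\cL)\leq10r\cL$ of them for each $j$. The total is at most $26210\,r\cL\, e^{6001r\cL}\leq e^{7000r\cL}$.
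\end{proof}

\section{Proofs of the main results}

Throughout this section, we write $\delta_j=1-\beta_j$ and
\[
B=20(n+n')\log(C(\pi)Q).
\]

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Put $\pi_0=\pi$. Passing to contragredients does not change ranks or conductors, so we may write the two pairs as $(\tilde\pi_1,1-\delta_1)$ and $(\tilde\pi_2,1-\delta_2)$. In the case \eqref{eq:bad}, we have $n\leq n'$, and Lemma~\ref{lem:nonreal} gives
\[
\LM(\delta_1,\delta_2)=\delta_1\geq\frac{1}{38n\log(C(\pi)Q)}>\frac1B.
\]

Otherwise, let $D(s)$ be as in Proposition~\ref{prop:D}. Let $n_j$ be the rank of $\pi_j$, and put
\[
d_{jk}=n_jn_k[F:\Q],\qquad C_{jk}=C(\pi_j)^{n_k}C(\pi_k)^{n_j},\qquad d=\sum_{j,k=0}^2d_{jk},\qquad\cL=\frac{2B}{5}.
\]
By \eqref{eq:BH},
\[
9^d\leq\prod_{j,k=0}^2C_{jk}\leq(C(\pi)Q^2)^{2(n+2n')}\leq e^\cL.
\]
In particular, $9\leq d\leq\cL/2$. Since $0\leq\delta_j+\delta_k\leq1/2$, Lemma~\ref{lem:convex} gives
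\[
|L(-2+\delta_j+\delta_k+it,\pi_j\times\tilde\pi_k)|\leq5^{-d_{jk}}C_{jk}^{5/2}e^{d_{jk}t^2/9}.
\]
Each of these nine upper bounds is at least $1$. Their product therefore bounds $|D(-2+it)|$ even if some factors are absent from $D(s)$, and \eqref{eq:growth} holds. Proposition~\ref{prop:D} and Lemma~\ref{lem:pintz} now yield
\[
\LM(\delta_1,\delta_2)\geq\frac{\LM(\eta_1,\eta_2)}{2}\geq\frac{1}{2.2\cL}>\frac1B.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both regions lie in $\beta\geq3/4$. Part (b) follows from Theorem~\ref{thm:two}, because $\LM(\delta_1,\delta_2)\leq\max\{\delta_1,\delta_2\}$. For part (a), suppose that two pairs satisfy \eqref{eq:main}, with $C(\pi_1)\leq C(\pi_2)$. Take $Q=C(\pi_2)$ and $u=\epsilon\log(C(\pi)Q)$. Then $B\delta_1\leq u$ and $B\delta_2\leq ue^{-u}$, so
\begin{equation}
\label{eq:final}
B\,\LM(\delta_1,\delta_2)\leq\LM(u,ue^{-u})=1-e^{-u}<1.
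\end{equation}
This contradicts Theorem~\ref{thm:two}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twists}]
Apply Theorem~\ref{thm:main}(a) with $\epsilon'=\epsilon/\log(C(\pi)C(\pi'))$, noting that $\epsilon'\leq\epsilon/n'$. By \eqref{eq:BH}, we have $C(\pi'\otimes\chi)\leq C(\pi')C(\chi)^{n'}$. Hence $(C(\pi)C(\pi'\otimes\chi))^{-\epsilon'}\geq e^{-1}C(\chi)^{-\epsilon}$, and $20e<55$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:t}]
The representations $\pi'\otimes|\cdot|^{it}$ are pairwise distinct, and they satisfy $C(\pi)C(\pi'\otimes|\cdot|^{it})\leq A(t)$. Thus the first claim follows from Theorem~\ref{thm:main}(b). If two zeros in the second region have ordinates with $|\gamma_1|\leq|\gamma_2|$, then the first claim with $T=|\gamma_2|$ forces $A(\gamma_2)>A(\gamma_1)^2$. The presence of $k\geq1$ such zeros with $|t|\leq T$ therefore implies that $\log A(T)\geq2^{k-1}\log9>2^k$.
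\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ranks}]
Suppose that there are two such pairs, with $\pi_j\in\kF_{n_j}$. Put $N_j=n+n_j$ and $\ell_j=N_j\log(C(\pi)C(\pi_j))$, so that $2\leq N_j\leq\sqrt{\ell_j}$. We may assume that $\ell_1\leq\ell_2$. Since $\sqrt{\epsilon\ell_j}\leq e^{\epsilon\ell_j/2}$, we have
\[
\delta_j\leq\frac{\epsilon e^{-\epsilon\ell_j/2}}{20\sqrt{\ell_j}}<\frac14.
\]
Take $n'=\max\{n_1,n_2\}$ and $Q=\max\{C(\pi_1),C(\pi_2)\}$. Then $B=20N_j\ell_k/N_k$ for some $j,k\in\{1,2\}$. This is at most $20\ell_2$ if $j=k$, and at most $10\ell_k\sqrt{\ell_j}$ if $j\neq k$. In all cases, $B\leq10\ell_2\sqrt{\ell_1}$. With $u=\epsilon\ell_2/2$, we again have $B\delta_1\leq u$ and $B\delta_2\leq ue^{-u}$, and \eqref{eq:final} contradicts Theorem~\ref{thm:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
The sum is finite by Proposition~\ref{prop:density}, and we may assume that it has at least two terms. Order the zeros so that $\delta_1\leq\delta_2\leq\cdots$, and put $\xi_j=B\delta_j$. The $j$-th term is then $e^{-50000\xi_j}$.

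By Theorem~\ref{thm:two}, we have $\LM(\xi_1,\xi_2)>1$. It follows that $\xi_2>1$ and $\log(\xi_2/\xi_1)\leq\xi_2-\xi_1$. Thus $u=e^{-\xi_2}$ satisfies $u<1/e$ and $u<\xi_1$, and the first term is at most $e^{-2u}\leq1-u$.

For $j\geq2$, Proposition~\ref{prop:density} with $r=\delta_j$ gives
\[
j\leq\exp(7000\max\{\xi_j/10,1\})\leq e^{7000\xi_j}.
\]
Hence the $j$-th term is at most $u/j^2$, and the whole sum is at most
\[
1-u+(\zeta(2)-1)u<1.
\]
The final assertion follows, because $k+1$ pairs in the stated region would contribute at least $1$ to the sum.
\end{proof}

\end{document}
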